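\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ee}{\varepsilon}

\title{Selfless reduced crossed products without exactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a countable group with an element of infinite order, or with arbitrarily large finite subgroups. We prove that $C(X)\rtimes_r G$ has strict comparison for every free minimal action of $G$ on a finite-dimensional compact metrizable space $X$. Consequently the crossed product is purely infinite or has stable rank one, and it is selfless exactly when there is at most one invariant probability measure. No amenability, exactness, rapid decay, negative curvature or dynamical comparison is assumed. For the reduced amalgamated free products and HNN extensions that arise from free actions on such spaces, it follows that selflessness is equivalent to being simple with at most one trace.
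\end{abstract}
\maketitle

\section{Introduction}

A free minimal action of a countable group $G$ on a compact space $X$ gives a simple $C^*$-algebra $C(X)\rtimes_rG$ whose tracial states are the invariant probability measures. It is a basic problem to decide how much of the algebra these measures control. When there are none, one asks whether the algebra is purely infinite. When there are some, one asks whether it has stable rank one and strict comparison. The dimension of $X$ matters, since Giol and Kerr found free minimal actions of $\Z$ on infinite-dimensional spaces for which strict comparison fails \cite{GK}. For finite-dimensional $X$ and amenable $G$ the answer is positive, by the work of Kerr--Szab\'o \cite{KS} and the recent comparison theorem of Glasner--Liu \cite{GL}.

Outside the nuclear setting these questions are now studied through Robert's notion of selflessness \cite{Rob}, which covers the finite and infinite cases together. It was used in \cite{AGKP} to prove strict comparison for $C_r^*(\mathbb F_2)$, and it has since been established for groups with topologically free extreme boundaries \cite{Oza}, for $C^*$-simple linear groups \cite{Vig}, and for finitely generated $C^*$-simple groups with rapid decay \cite{ACW}. Gao, Kunnawalkam Elayavalli, Patchell and Teryoshin proved it for reduced amalgamated free products and HNN extensions under an analogue of weak malnormality \cite{GKPT}. In each of these results a strong geometric or analytic hypothesis supplies the control of the reduced norm.

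We show that for free actions almost no hypothesis on the group is needed. Our only assumption is the following.
\begin{equation}\tag{$*$}\label{star}
\parbox{0.85\linewidth}{$G$ has an element of infinite order, or $G$ has finite subgroups of arbitrarily large order.}
\end{equation}
This holds for every group that does not have bounded exponent. In particular it holds for all nontrivial torsion-free groups, and for non-exact groups such as those of \cite{Osa}.

\begin{theorem}\label{thm:comparison}
Let $G$ be a countable group satisfying \eqref{star}, acting freely and minimally on a nonempty compact metrizable space $X$ of finite covering dimension. Then $C(X)\rtimes_rG$ has strict comparison with respect to its tracial states. It is purely infinite if $X$ has no invariant probability measure, and it is pure and has stable rank one otherwise.
\end{theorem}

Combined with theorems of Ozawa and Robert, this decides selflessness for all of these algebras.

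\begin{theorem}\label{thm:selfless}
In the setting of Theorem \ref{thm:comparison}, let $A=C(X)\rtimes_rG$.
\begin{enumerate}
\item If there is no invariant probability measure, then $(A,\rho)$ is selfless for every state $\rho$.
\item If there is exactly one, then $A$ is selfless with respect to its trace.
\item If there is more than one, then $(A,\rho)$ is not selfless for any state $\rho$.
\end{enumerate}
\end{theorem}

The authors of \cite{GKPT} raise the question of whether non-simplicity and multiple traces are the only obstructions to selflessness of an amalgamated free product; see also \cite{KE}. If $G=G_1*_HG_2$ acts on $X$, then
\[
C(X)\rtimes_rG=(C(X)\rtimes_rG_1)*_{C(X)\rtimes_rH}(C(X)\rtimes_rG_2),
\]
where the product is reduced with respect to the canonical expectations. Similarly, an HNN extension of groups gives a reduced HNN extension of crossed products. All conjugates of the amalgam by group elements contain $C(X)$, so group elements cannot provide the orthogonality required in \cite{GKPT}. For this class we obtain a positive answer with no malnormality condition.

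\begin{theorem}\label{thm:amalgam}
Let $G$ be a countable group which is an HNN extension, or an amalgamated free product $G_1*_HG_2$ with $H\ne G_1,G_2$. Let $G$ act freely on a nonempty finite-dimensional compact metrizable space $X$. Then $C(X)\rtimes_rG$ is selfless for some state if and only if it is simple and has at most one tracial state.
\end{theorem}

Let us describe the proof of Theorem \ref{thm:comparison} when $X$ is the Cantor set. An inequality between the measures of two clopen sets gives a fractional matching from one into the other. Cancelling short cycles makes the support of this matching a graph of large girth. If that graph were a forest, it would be easy to build an operator on it which is bounded below. The difficulty is that Cayley graphs can contain expanders of large girth \cite{Osa}, so a local estimate does not control the reduced norm.

The main new observation, Lemma \ref{lem:template}, is that such expanders cannot be assembled from long segments of the cosets of a cyclic subgroup, or from the cosets of a large finite subgroup. Indeed, two dense configurations of this kind have translates whose intersection is still dense. A single configuration therefore serves as a finite template that detects all the others. We use this twice. First, it compares clopen sets. Second, together with the Furstenberg boundary, it shows that every positive element is approximated in the Cuntz semigroup by clopen sets.

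We end the introduction with the closest earlier work. Pure infiniteness was proved for strong boundary actions by Laca--Spielberg \cite{LS}, for Cantor actions of exact groups under an unperforation hypothesis by R{\o}rdam--Sierakowski \cite{RS}, and for amenable actions of groups with paradoxical towers in \cite{GGKN}. Glasner--Liu \cite{GL} proved dynamical comparison for zero-dimensional actions of amenable groups, and Elek--Tim\'ar \cite{ET} proved it for minimal Cantor actions with topologically amenable orbit relation. Thus the nuclear case of Theorem \ref{thm:comparison} on the Cantor set is known, without \eqref{star}. Dynamical comparison can fail for topologically free minimal actions \cite{BP}, and we neither assume nor prove it. In the nonnuclear tracial case, Bell proved selflessness for certain families of Cantor actions \cite{Bel1}, including subodometers of $C^*$-selfless groups \cite{Bel2}. Several of our tools are standard: cycle cancelling for transportation problems, the restricted isometry argument of \cite{BDDW}, the method of conditional expectations \cite{AlS}, the covering argument of Ornstein--Weiss \cite{OW}, and the passage from strong proximality to averaging found in \cite{Haa,Ken}.

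\section{Preliminaries on selflessness and crossed products}

For positive elements we write $a\precsim b$ if $x_n^*bx_n\to a$ for some sequence $(x_n)$, and $a\sim b$ if $a\precsim b\precsim a$. We use the following standard facts without comment. If $\|a-b\|<\ee$, then $(a-\ee)_+\precsim b$. If $(a-\ee)_+\precsim b$ for all $\ee>0$, then $a\precsim b$. We have $(x^*x-\ee)_+\sim(xx^*-\ee)_+$. Finally, $a+b\precsim a\oplus b$, with equivalence when $ab=0$. For a trace $\tau$ put $d_\tau(a)=\lim_n\tau(a^{1/n})$.

\begin{definition}
A simple unital $C^*$-algebra $A$ has \emph{strict comparison} if $a\precsim b$ whenever $a,b\in M_n(A)_+$, $b\ne0$, and $d_\tau(a)<d_\tau(b)$ for all tracial states $\tau$.
\end{definition}

If $A$ has no tracial state, this says that $A$ is purely infinite. Let $f_\ee$ be the continuous function which is $0$ on $[0,\ee/2]$, is $1$ on $[\ee,\infty)$, and is linear in between. Since the trace space is compact, for $a,b$ as in the definition and $\ee>0$ there are $\delta,\kappa>0$ such that $f_\delta(b)\ne0$ and
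\begin{equation}\label{eq:gap}
\tau(f_\ee(a))+\kappa<\tau(f_\delta(b))\qquad\text{for all tracial states }\tau.
\end{equation}

\begin{definition}[\cite{Rob}]
Let $\rho$ be a state on $A$ with faithful GNS representation. The pair $(A,\rho)$ is \emph{selfless} if, for some ultrafilter $\cU$, the diagonal embedding of $A$ extends to a state-preserving embedding of the reduced free product $A*_rC(\T)$ into $(A^\cU,\rho^\cU)$. Here $C(\T)$ carries the Haar state.
\end{definition}

\begin{theorem}\label{thm:known}
Let $A$ be a separable unital infinite-dimensional $C^*$-algebra.
\begin{enumerate}
\item If $(A,\rho)$ is selfless, then $A$ is simple and has at most one tracial state \cite{Rob,Gou}.
\item If $A$ is simple and purely infinite, then $(A,\rho)$ is selfless for every state $\rho$ \cite{Oza}.
\item If $A$ is simple, has a unique tracial state $\tau$, and has strict comparison, then $(A,\tau)$ is selfless \cite[Theorem 1.1]{Rob2}.
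\item If $A$ is simple, has a tracial state, and has strict comparison, then $A$ is pure \cite{Thi}, and hence has stable rank one \cite{Lin}.
\end{enumerate}
\end{theorem}

From now on a countably infinite group $G$ acts freely on a nonempty compact metrizable space $X$, and $A=C(X)\rtimes_rG$. We write $\lambda_g$ for the canonical unitaries, $E\colon A\to C(X)$ for the canonical expectation, and $\cM$ for the possibly empty set of invariant probability measures. It is well known that $A$ is simple exactly when the action is minimal \cite{ArS}, and that the tracial states of $A$ are the states $\tau_\mu=\mu\circ E$ with $\mu\in\cM$.

\begin{lemma}\label{lem:dominate}
For every nonzero $b\in A_+$ there is a nonzero $f\in C(X)_+$ with $f\precsim b$.
\end{lemma}

\begin{proof}
Assume $\|E(b)\|=1$ and choose a self-adjoint finite sum $b_0=\sum_{g\in F}f_g\lambda_g$ with $\|b-b_0\|<1/4$. There is a nonempty open set $O$ on which $E(b_0)>1/2$, with $gO\cap O=\emptyset$ for $g\in F\setminus\{e\}$. If $f\ge0$ is supported in $O$, then $fbf\ge fb_0f-f^2/4\ge f^2/4$.
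\end{proof}

We need two results from topological dynamics. The first follows from the amenability of the point stabilizers of the Furstenberg boundary \cite[Proposition 2.7]{BKKO}.

\begin{lemma}\label{lem:boundary}
There are a compact Hausdorff $G$-space $\Omega$ and a point $\omega\in\Omega$ with amenable stabilizer such that the following holds. For every neighborhood $O$ of $\omega$ and every $\beta>0$, there is a finitely supported probability measure $\nu$ on $G$ with
\[
\nu(\{s:s\omega'\notin O\})\le\beta\qquad\text{for all }\omega'\in\Omega.
\]
\end{lemma}

\begin{proof}
Let $\omega$ be any point of the Furstenberg boundary $\Omega$. Choose $\varphi\in C(\Omega)_+$ with $\varphi(\omega)=0$ and $\varphi=1$ off $O$. By minimality and strong proximality, $\inf_s\int\varphi\circ s\,dm=0$ for every positive Radon measure $m$. By the Hahn--Banach theorem, some convex combination of the functions $\varphi\circ s$ has norm at most $\beta$.
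\end{proof}

\begin{theorem}[{\cite[Theorem 3.8]{Sza}}]\label{thm:szabo}
If $\dim X\le d<\infty$, then $X$ has a base of open sets $O$ such that $g_0\partial O\cap\dots\cap g_d\partial O=\emptyset$ whenever $g_0,\dots,g_d\in G$ are distinct.
\end{theorem}

The last preliminary is a form of the restricted isometry property.

\begin{lemma}\label{lem:rip}
For every $\ee>0$ there is $\beta(\ee)>0$ with the following property. For every finite set $N$ and every $\theta\in[0,1]$, there is a subspace of $\ell^2(N)$ of dimension $\lfloor\theta|N|\rfloor$ whose vectors satisfy
\[
\|1_J\xi\|^2\le(\theta+\ee)\|\xi\|^2\qquad\text{for all }J\subset N\text{ with }|J|\le\beta(\ee)|N|.
\]
\end{lemma}

\begin{proof}
Put $n=|N|$ and let $p$ be a Haar distributed projection of rank $r=\lfloor\theta n\rfloor$. By concentration on the sphere, a fixed unit vector $\zeta$ satisfies $|\langle p\zeta,\zeta\rangle-r/n|\le\ee/2$ outside an event of probability $2e^{-c\ee^2n}$, where $c>0$ is universal.

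Let $0<\beta<1$ and $k=\lfloor\beta n\rfloor$. We may assume $k\ge1$. For each $J$ of size $k$, take a $1/4$-net of at most $81^k$ points in the unit sphere of $\ell^2(J)$. The estimate holds on all these nets outside an event of probability $2(81e/\beta)^{\beta n}e^{-c\ee^2n}$. If $\beta$ is small, this is less than $1$ for all $n\ge1/\beta$. The norm of a self-adjoint matrix is at most twice the maximum modulus of its quadratic form on a $1/4$-net. Hence some $p$ satisfies $\|1_Jp1_J\|\le r/n+\ee$ for all such $J$, and its range is the required subspace.
\end{proof}

\section{Proofs of main results}

Throughout this section $G$ satisfies \eqref{star}. Until Subsection \ref{sub:final}, $X$ is the Cantor set and the action is free and minimal.

\subsection{Blocks and templates}

Since the action is free, $A$ is faithfully represented on $\ell^2(X)$ by $f\delta_x=f(x)\delta_x$ and $\lambda_g\delta_x=\delta_{gx}$. This representation is a direct sum over the orbits, and $\tau_\mu(a)=\int\langle a\delta_x,\delta_x\rangle\,d\mu(x)$. Let $\cA\subset A$ be the dense $*$-subalgebra of finite sums $\sum f_g\lambda_g$ with locally constant coefficients.

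For a finite set $L\subset G$, an \emph{$L$-coloring} is a clopen partition $X_1,\dots,X_n$ of $X$ such that, for each $i$, the sets $Lx$ with $x\in X_i$ are pairwise disjoint. Colorings exist by freeness and compactness. Several constructions below run through the classes of a coloring in order, and treat all points of one class simultaneously. Each choice is made by a fixed rule from finitely many locally constant data, so the outcome is again locally constant.

A \emph{tiling} is given by a clopen set $C$ and a locally constant map $c\mapsto K(c)$ from $C$ to the nonempty finite subsets of $G$, such that the \emph{tiles} $K(c)c$ are pairwise disjoint. Their union $W$ is clopen, and for $\varphi\in C(X)$ and $\mu\in\cM$ we have
\begin{equation}\label{eq:mass}
\int_W\varphi\,d\mu=\int_C\sum_{x\in K(c)c}\varphi(x)\,d\mu(c).
\end{equation}
A locally constant choice of an operator on $\ell^2(T)$ for each tile $T$ defines an element of $\cA$. A self-adjoint element of this form can be diagonalized, tile by tile, by a unitary in $\cA$ which is the identity off $W$. In particular, a projection of this form is unitarily equivalent to the indicator of a clopen set.

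The next lemma is the only place where \eqref{star} is used.

\begin{lemma}\label{lem:blocks}
For arbitrarily large integers $q$, there are a set $I\subset G$ with $|I|\le2q$ and $|I^{-1}I|\le4q$, and a tiling of all of $X$ in which each tile has at least $q$ points and is contained in a set of the form $Ic$.
\end{lemma}

\begin{proof}
If $I$ is a finite subgroup of order $q$, take the $I$-orbits as tiles. If $z\in G$ has infinite order, let $I=\{e,z,\dots,z^{2q-1}\}$ and $L=\{z^k:|k|<q\}$. Run through an $L$-coloring, and select $x$ if no point of $Lx$ has yet been selected. On each $z$-orbit the gaps between selected points have length between $q$ and $2q-1$. Cutting at the selected points gives the tiles.
\end{proof}

We call the tiles of such a tiling \emph{blocks of scale $q$}. A \emph{block set} is a finite union of blocks lying in one orbit. The following lemma says that if some block set overlaps substantially with its translate by $t$, then there is one finite set whose translates detect this overlap in every block set.

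\begin{lemma}\label{lem:template}
Fix blocks of scale $q$, an element $t\in G$, and $\delta>0$. Then one of the following holds.
\begin{enumerate}
\item Every block set $Y$ satisfies $|Y\cap t^{-1}Y|\le\delta|Y|$.
\item There is a nonempty finite set $D\subset G$, called a \emph{template}, such that every block set $Y$ satisfies
\begin{equation}\label{eq:template}
\frac1{|D|}\sum_{x\in X}n_x(Y)\le\frac{4|Y|}{\delta q},
\end{equation}
where $n_x(Y)$ is the number of blocks of $Y$ that meet $(D\cup tD)x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (1) fails for a block set $Y_0\subset Gx_0$. Put
\[
D=\{g\in G:gx_0\in Y_0\cap t^{-1}Y_0\},
\]
so that $|D|>\delta|Y_0|$. Since $Y_0$ has at most $|Y_0|/q$ blocks, $D\cup tD$ is covered by at most $|Y_0|/q$ sets of the form $Ig$. If a block $B\subset Ic$, in any orbit, meets $Igx$, then $x\in g^{-1}I^{-1}Ic$. Hence $B$ meets $(D\cup tD)x$ for at most $(|Y_0|/q)\cdot4q\le4|D|/\delta$ points $x$. Now sum over the at most $|Y|/q$ blocks of $Y$.
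\end{proof}

We will combine \eqref{eq:template} with the fact that each point of $X$ lies in $Dx$ for exactly $|D|$ points $x$. There is no bound on the size of $D$, and none will be needed.

\subsection{Comparison of clopen sets}

A \emph{transport} is a function $w\colon X\times X\to[0,\infty)$ such that $y\mapsto w(y,gy)$ is locally constant for each $g$, and $w(y,v)=0$ unless $v\in Sy$, for some finite set $S\subset G$. We call $S$ a \emph{set of moves} for $w$.

\begin{lemma}\label{lem:transport}
Let $U,V$ be clopen sets with $V\ne\emptyset$ and $10\mu(U)<\mu(V)$ for all $\mu\in\cM$. Then there are $\eta>0$, an integer $Q\ge1$ and a transport $w$ with values in $Q^{-1}\Z$ such that, for all $y,v\in X$,
\[
\sum_{v'}w(y,v')\ge10\cdot1_U(y)+\eta,\qquad\sum_{y'}w(y',v)\le1_V(v).
\]
\end{lemma}

\begin{proof}
For locally constant $f,f'\ge0$, write $f\preceq f'$ if some transport satisfies $\sum_vw(y,v)=f(y)$ and $\sum_yw(y,v)\le f'(v)$. This relation extends $\le$, respects sums and positive multiples, and satisfies $f\preceq f\circ g$. It is transitive, since transports from $f$ to $f'$ and from $f'$ to $f''$ compose by the formula $\sum_{f'(z)>0}w(y,z)w'(z,v)/f'(z)$.

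By compactness of $\cM$, there is $\eta>0$ such that $f=10\cdot1_U+3\eta$ satisfies $\int f\,d\mu<\mu(V)$ for all $\mu\in\cM$. By the Hahn--Banach theorem there are finitely many $h_i\in C(X,\R)$ and $g_i\in G$ with
\[
1_V-f>\sum_i(h_i\circ g_i-h_i).
\]
Indeed, otherwise separation from the open cone of strictly positive functions would give $\mu\in\cM$ with $\int(1_V-f)\,d\mu\le0$. We may take the $h_i$ to be locally constant and nonnegative. With $h=\sum_ih_i$ we get $f+h\preceq1_V+h$. By minimality $h\preceq k1_V$ for some $k$. Iterating,
\[
mf\preceq mf+h\preceq m1_V+h\preceq(m+k)1_V\qquad(m\ge1).
\]
Taking $m$ large gives $10\cdot1_U+2\eta\preceq1_V$. If $S$ is a set of moves for this transport, choose $Q\ge|S|/\eta$ and round all values down to multiples of $1/Q$.
\end{proof}

\begin{proposition}\label{prop:small}
If $U,V$ are clopen, $V\ne\emptyset$, and $10\mu(U)<\mu(V)$ for all $\mu\in\cM$, then $1_U\precsim1_V$ in $A$.
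\end{proposition}

\begin{proof}
Take $\eta,Q,w$ from Lemma \ref{lem:transport}, and let $S$ be a set of moves for $w$. With the notation of Lemma \ref{lem:rip}, put
\[
\beta=\beta\Big(\frac1{10Q}\Big),\qquad\delta=\frac{\beta\eta}{2Q|S|^2}.
\]
Fix blocks of scale $q\ge\max(4/\delta^2,\,20Q/\eta)$. Apply Lemma \ref{lem:template} to each $t\in S^{-1}S$, and let $M$ bound the sizes of the resulting templates.

For a block $B$ put $w(B,v)=\sum_{y\in B}w(y,v)$. These weights are nonnegative multiples of $1/Q$, vanish unless $v\in SB$, and satisfy
\begin{equation}\label{eq:marginals}
\sum_vw(B,v)\ge10|U\cap B|+\eta|B|,\qquad\sum_Bw(B,v)\le1_V(v).
\end{equation}
Their \emph{support graph} is the bipartite graph in which $B$ is joined to $v$ when $w(B,v)>0$.

\smallskip
\emph{Step 1: removing short cycles.} Given a cycle in the support graph, alternately raise and lower the weights along it by the same amount, until one weight becomes zero. This preserves the sums in \eqref{eq:marginals}, keeps the weights in $Q^{-1}\Z$, removes an edge, and creates none.

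Choose a finite set $L\subset G$ such that the points on any cycle of length at most $2M$ through $v$ lie in $Lv$. Run through an $L$-coloring. At each $v$, repeat the above operation until no such cycle passes through $v$. Operations at different points of one class involve disjoint sets of edges. We may therefore assume that the support graph has no cycle of length at most $2M$.

\smallskip
\emph{Step 2: sparsity.} Let $\cB$ be a nonempty finite family of blocks in one orbit, with union $Y$. Call a point \emph{shared} if it is joined to at least two members of $\cB$. We claim that some $B\in\cB$ is joined to at most $|S|^2\delta|B|$ shared points.

For each edge $(B,v)$ with $B\in\cB$ and $v$ shared, choose another $B'\in\cB$ joined to $v$. Choose also $s,s'\in S$ with $y=s^{-1}v\in B$ and $s'^{-1}v\in B'$. The triple $(s,s',y)$ determines $(B,v)$. Let $Y_{s,s'}$ be the set of points $y$ that occur with $s,s'$. It suffices to show that $|Y_{s,s'}|\le\delta|Y|$.

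Put $t=s'^{-1}s$. Then $Y_{s,s'}\subset Y\cap t^{-1}Y$, so we may assume that $t$ has a template $D$. Regard $y\in Y_{s,s'}$ as an edge between the block of $y$ and the block of $ty$. These two blocks are distinct, and both are joined to $sy$ in the support graph. Distinct points $y$ give distinct points $sy$, so a cycle formed by $\ell$ of these edges gives a cycle of length $2\ell$ in the support graph. Since $|D|\le M$, the edges in $Y_{s,s'}\cap Dx$ form a forest on at most $n_x(Y)$ blocks. By \eqref{eq:template},
\[
|Y_{s,s'}|=\frac1{|D|}\sum_x|Y_{s,s'}\cap Dx|\le\frac1{|D|}\sum_xn_x(Y)\le\frac{4|Y|}{\delta q}\le\delta|Y|.
\]

\smallskip
\emph{Step 3: the operator.} For a block $B$ and $1\le k\le Q$, let $N_k=\{v:w(B,v)=k/Q\}$. Call $k$ \emph{large} if $|N_k|\ge\eta|B|/(2Q)$. The other sets $N_k$ carry total weight at most $\eta|B|/2$. For each large $k$, take the subspace of $\ell^2(N_k)$ given by Lemma \ref{lem:rip} with $\theta=k/(10Q)$ and $\ee=1/(10Q)$. By \eqref{eq:marginals}, the direct sum of these subspaces has dimension at least
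\[
\tfrac1{10}\big(10|U\cap B|+\tfrac12\eta|B|\big)-Q\ge|U\cap B|.
\]
Let $\Gamma_B$ be an isometry from $\ell^2(U\cap B)$ into this direct sum. We have $|S|^2\delta|B|\le\beta|N_k|$ for large $k$, and $\theta+\ee\le k/(5Q)$. So if $\zeta$ is in the range of $\Gamma_B$, and $J$ is a set of at most $|S|^2\delta|B|$ neighbors of $B$, then
\begin{equation}\label{eq:weighted}
\sum_{v\in J}\frac{|\zeta(v)|^2}{w(B,v)}\le\frac15\|\zeta\|^2.
\end{equation}
Choosing the $\Gamma_B$ in a locally constant way gives an element $\Gamma=\sum_B\Gamma_B$ of $1_V\cA1_U$.

Let $\xi=\sum_{B\in\cB}\xi_B$, where $\cB$ is a finite family of blocks in one orbit and $\xi_B\in\ell^2(U\cap B)$. By applying Step 2 repeatedly, order $\cB$ so that, for each $B$, the set $J_B$ of points joined both to $B$ and to a later block has size at most $|S|^2\delta|B|$. Write $\Gamma_B\xi_B=\zeta_B'+\zeta_B''$, where $\zeta_B''$ is the restriction to $J_B$. The vectors $\zeta_B'$ have disjoint supports. Since $w\le1$, \eqref{eq:weighted} gives $\|\sum_B\zeta'_B\|^2\ge\frac45\|\xi\|^2$. By Cauchy--Schwarz, \eqref{eq:marginals} and \eqref{eq:weighted},
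\[
\Big\|\sum_B\zeta_B''\Big\|^2\le\sum_v\Big(\sum_Bw(B,v)\Big)\sum_{B:\,v\in J_B}\frac{|\zeta''_B(v)|^2}{w(B,v)}\le\frac15\|\xi\|^2.
\]
Thus $\|\Gamma\xi\|\ge\|\xi\|/\sqrt5$. It follows that $\Gamma^*1_V\Gamma\ge\frac15 1_U$, and so $1_U\precsim1_V$.
\end{proof}

\begin{theorem}\label{thm:clopen}
If $U,V$ are clopen, $V\ne\emptyset$, and $\mu(U)<\mu(V)$ for all $\mu\in\cM$, then $1_U\precsim1_V$ in $A$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:small} we may assume that $\cM\ne\emptyset$. Let $\kappa=\min_{\mu}(\mu(V)-\mu(U))>0$. Enumerate $G=\{g_1,g_2,\dots\}$, put $U_0=U$ and $V_0=V$, and define
\[
W_n=U_{n-1}\cap g_n^{-1}V_{n-1},\qquad U_n=U_{n-1}\setminus W_n,\qquad V_n=V_{n-1}\setminus g_nW_n.
\]
Then $1_{U\setminus U_n}\sim1_{V\setminus V_n}$, $\mu(V_n)\ge\kappa$, and $g_nU_n\cap V_n=\emptyset$. The invariant set $G\cdot\bigcap_nU_n$ is disjoint from $\bigcap_nV_n$, so it is null for every ergodic $\mu$, and hence for every $\mu\in\cM$. By Dini's theorem there is $n$ with $10\mu(U_n)<\kappa$ for all $\mu\in\cM$. Now apply Proposition \ref{prop:small} to $U_n$ and $V_n$.
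\end{proof}

\subsection{Sparse tilings}

Fix $\Omega$ and $\omega$ as in Lemma \ref{lem:boundary}, and let $\Lambda$ be the amenable stabilizer of $\omega$. We construct two tilings. The first separates the moves inside $\Lambda$, and the second makes the moves outside $\Lambda$ sparse.

\begin{lemma}\label{lem:amenable}
Let $F\subset\Lambda$ be finite and symmetric, and let $0<\delta<1$. There is a tiling of a clopen set $W$, with $\mu(W)\ge1-2\delta$ for all $\mu\in\cM$, such that each tile lies in a $\Lambda$-orbit, and $y$ and $gy$ lie in the same tile whenever $g\in F$ and $y,gy\in W$.
\end{lemma}

\begin{proof}
Choose a nonempty finite $K\subset\Lambda$ such that $\partial K=\{k\in K:Fk\not\subset K\}$ has size at most $\delta^2|K|$. Run through a $K$-coloring. Select $x$ if at least $\delta|K|$ points of $Kx$ are not yet covered, and cover the set $T_x$ of these points. At the end every set $Kx$ has fewer than $\delta|K|$ uncovered points, so the uncovered set has measure at most $\delta$.

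Take as tiles the sets $T_x'=T_x\setminus(\partial K)x$. Since $|T_x'|\ge(1-\delta)|T_x|$, the measure bound follows from \eqref{eq:mass}. Suppose that $y\in T_x'$ and $gy\in T'_{x'}$, with $g\in F$ and $x\ne x'$. Then $gy\in Kx$, so $x'$ was selected before $x$. By symmetry $x$ was selected before $x'$, which is absurd.
\end{proof}

The second tiling is obtained from a random one by the method of conditional expectations. Let $\nu$ be a probability measure on a finite set $S$, and let $\EE$ denote expectation when the values of $\sigma\colon X\to S$ are independent with law $\nu$. A \emph{local function} is a function of the form $\varphi(x,\sigma)=\Phi(x,(\sigma(gx))_{g\in L})$, where $L\subset G$ is finite and $\Phi\colon X\times S^L\to\R$ is locally constant.

\begin{lemma}\label{lem:derandom}
If $\varphi$ is local and $\EE\,\varphi(x,\sigma)\le c$ for all $x$, then there is a locally constant $\sigma\colon X\to S$ with $\int\varphi(x,\sigma)\,d\mu(x)\le c$ for all $\mu\in\cM$.
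\end{lemma}

\begin{proof}
We define $\sigma$ successively on the classes $X_1,\dots,X_n$ of an $L^{-1}$-coloring. Let $\varphi_i(x)$ be the expectation of $\varphi(x,\sigma)$ once $\sigma$ has been fixed on $X_1\cup\dots\cup X_i$. For $v\in X_i$, the value $\sigma(v)$ affects only the points of $L^{-1}v$, and these sets are pairwise disjoint. Choose $\sigma(v)$ to minimize $\sum_{x\in L^{-1}v}\varphi_i(x)$. The minimum is at most the $\nu$-average, which is $\sum_{x\in L^{-1}v}\varphi_{i-1}(x)$. By \eqref{eq:mass}, $\int\varphi_i\,d\mu\le\int\varphi_{i-1}\,d\mu$ for all $\mu\in\cM$.
\end{proof}

\begin{proposition}\label{prop:sparse}
Let $F\subset G\setminus\Lambda$ be finite and let $0<\gamma<1$. There is a tiling with the following properties.
\begin{enumerate}
\item Every tile has at least $1/\gamma$ points.
\item The union of the tiles has measure at least $1-\gamma$ for every $\mu\in\cM$.
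\item If $Z$ is a finite union of tiles in one orbit, then
\[
|\{(v,g)\in Z\times F:gv\in Z\}|\le\gamma|Z|.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a neighborhood $O$ of $\omega$ with $gO\cap O=\emptyset$ for all $g\in F$, and $\beta>0$ with $8|F|\beta\le\gamma$. Let $\nu$ be given by Lemma \ref{lem:boundary}, and let $S$ be its support. Put $\mathcal J=S\times F\times S$ and choose $\delta>0$ with $8|\mathcal J|\delta\le\gamma$. Fix blocks of a scale $q\ge2/\gamma$, which will be taken large.

For $\sigma\colon X\to S$ and a block set $Y$, put
\[
T(Y)=\{v\in X:\sigma(v)^{-1}v\in Y\}.
\]
The sets $T(B)$, as $B$ runs over the blocks, are pairwise disjoint. The tiles will be chosen among them. Let $e(Y)$ be the number of pairs $(v,g)\in T(Y)\times F$ with $gv\in T(Y)$.

\smallskip
\emph{Step 1: the mean.} Suppose that $Y\subset Gx_0$. Put $\rho(v)=\nu(\{s:s^{-1}v\in Y\})$ and $N=\{kx_0:k\in G,\ k\omega\notin O\}$. If $v\in Gx_0$ and $g\in F$, then $v\ne gv$, and at least one of these two points lies in $N$. Hence
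\begin{equation}\label{eq:mean}
\begin{split}
\EE\,e(Y)=\sum_{v,g}\rho(v)\rho(gv)&\le2|F|\sum_{v\in N}\rho(v)\\
&=2|F|\sum_{y\in Y}\nu(\{s:sy\in N\})\le\frac\gamma4|Y|.
\end{split}
\end{equation}
For $j=(s,g,s')\in\mathcal J$ put $t_j=s'^{-1}gs$ and
\[
\kappa_j(y)=1_{\{\sigma(sy)=s\}}\,1_{\{\sigma(gsy)=s'\}}-\nu(s)\nu(s').
\]
Then $\EE\,\kappa_j(y)=0$ and $|\kappa_j|\le1$. Sorting the pairs $(v,g)$ according to the values $\sigma(v)$ and $\sigma(gv)$ gives
\begin{equation}\label{eq:deviation}
e(Y)-\EE\,e(Y)=\sum_{j\in\mathcal J}\ \sum_{y\in Y\cap t_j^{-1}Y}\kappa_j(y).
\end{equation}

\smallskip
\emph{Step 2: the deviation is controlled locally.} Fix $j$, and write $t=t_j$ and $\kappa=\kappa_j$. We claim that there is a local function $b_j\ge0$ such that, for every $\sigma$ and every block set $Y$,
\begin{equation}\label{eq:local}
\sum_{y\in Y\cap t^{-1}Y}\kappa(y)\le\delta|Y|+\sum_{y\in Y}b_j(y,\sigma),
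\end{equation}
and such that
\[
\EE\,b_j(y,\sigma)\le\ee_q:=\sum_{m\ge1}\big(16q^2e^{-\delta^4q/128}\big)^m.
\]
Note that $\ee_q\to0$ as $q\to\infty$.

In case (1) of Lemma \ref{lem:template} we take $b_j=0$. Otherwise let $D$ be a template. Call two distinct blocks adjacent if one contains a point $y$ and the other contains $ty$. Each block is adjacent to at most $4q$ others. Let $x\in X$, and let $\cC$ be a connected family of blocks, all of which meet $(D\cup tD)x$. Write $C$ for its union. We call $\cC$ \emph{bad at $x$} if
\[
\sum_{y\in Dx\cap C\cap t^{-1}C}\kappa(y)>\frac{\delta^2q}4|\cC|.
\]
Define $b_j(y,\sigma)$ to be the proportion of the points $x\in D^{-1}y$ for which the block of $y$ belongs to a family that is bad at $x$. This is a local function.

To prove \eqref{eq:local}, fix $x$ and split the $n_x(Y)$ blocks of $Y$ that meet $(D\cup tD)x$ into connected components. If $y\in Dx\cap Y\cap t^{-1}Y$, then the blocks of $y$ and $ty$ lie in the same component. Using $\kappa\le1$ on the bad components, we get
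\[
\sum_{y\in Dx\cap Y\cap t^{-1}Y}\kappa(y)\le\frac{\delta^2q}4n_x(Y)+\big|\{y\in Y\cap Dx:y\text{ lies in a bad component}\}\big|.
\]
Now sum over $x$, divide by $|D|$, and apply \eqref{eq:template}.

To bound the expectation, fix $x$ and a family $\cC$ of $m$ blocks. The sum that defines badness has mean zero and depends on at most $4qm$ values of $\sigma$. Changing one value changes the sum by at most $2$. By the bounded differences inequality \cite{McD}, $\cC$ is bad at $x$ with probability at most
\[
\exp\Big(-\frac{2(\delta^2qm/4)^2}{16qm}\Big)=e^{-\delta^4qm/128}.
\]
At most $(4q)^{2m}$ connected families of size $m$ contain a given block, as one sees by walking around a spanning tree. Summing over $m$ and averaging over $x\in D^{-1}y$ proves the claim.

\smallskip
\emph{Step 3: choosing the tiles.} For a block $B$, the number $|T(B)|$ is a sum of independent indicators and has mean $|B|$. Its variance is therefore at most $|B|$. Let $B_y$ be the block of $y$, and consider the local function
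\[
\varphi(y,\sigma)=\Big|\frac{|T(B_y)|}{|B_y|}-1\Big|+\sum_{j\in\mathcal J}b_j(y,\sigma).
\]
Its expectation is at most $q^{-1/2}+|\mathcal J|\ee_q$. We take $q$ so large that this is at most $\gamma^2/16$, and fix a locally constant $\sigma$ as in Lemma \ref{lem:derandom}.

Call $B$ \emph{good} if $\sum_{y\in B}\varphi(y,\sigma)\le\gamma|B|/8$, and take as tiles the sets $T(B)$ with $B$ good. For good $B$ we have $|T(B)|\ge(1-\gamma/8)|B|\ge|B|/2$, which gives (1). By \eqref{eq:mass} the good blocks cover measure at least $1-\gamma/2$, and (2) follows. Finally, if $Y$ is a block set consisting of good blocks, then \eqref{eq:mean}, \eqref{eq:deviation} and \eqref{eq:local} give
\[
e(Y)\le\Big(\frac\gamma4+|\mathcal J|\delta+\frac\gamma8\Big)|Y|\le\frac\gamma2|Y|\le\gamma|T(Y)|.\qedhere
\]
\end{proof}

\subsection{From positive elements to clopen sets}

\begin{theorem}\label{thm:projection}
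Let $h\in A$ be a positive contraction and let $\ee>0$. There are $c\in(0,1)$ and a projection $p\in A$, unitarily equivalent to the indicator of a clopen set, such that
\[
php\ge cp\qquad\text{and}\qquad\tau_\mu(p)\ge\tau_\mu(h)-\ee\quad\text{for all }\mu\in\cM.
\]
\end{theorem}

\begin{proof}
We may assume that $\ee<1$. Put $\delta=\ee/10$. Choose a self-adjoint $h_0=\sum_{g\in F}f_g\lambda_g\in\cA$, with $F$ symmetric, such that $\|h-h_0\|<\delta$. Let $h_1$ be the part of this sum over $F\cap\Lambda$.

\smallskip
\emph{Step 1: diagonalizing the amenable part.} Apply Lemma \ref{lem:amenable} to $F\cap\Lambda$ and $\delta$, to get a tiling of a set $W$. The operator $1_Wh_11_W$ acts tile by tile. So there is a unitary $u\in\cA$, which acts tile by tile and is the identity off $W$, such that $\Delta=u^*1_Wh_11_Wu$ is a locally constant function. For $\mu\in\cM$,
\begin{equation}\label{eq:trace}
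\int\Delta\,d\mu=\tau_\mu(1_Wh_0)\ge\tau_\mu(h)-3\delta.
\end{equation}
Only elements of $\Lambda$ occur in $u$. Hence the group elements that occur in $u^*(h_0-h_1)u$ lie in a finite symmetric set $F'\subset G\setminus\Lambda$. Call $P\subset X$ \emph{independent} if $F'P\cap P=\emptyset$. For independent $P\subset W$ we have $1_Pu^*h_0u1_P=\Delta1_P$. Thus $h'=u^*hu$ satisfies
\begin{equation}\label{eq:diagonal}
1_Ph'1_P\ge(\Delta-\delta)1_P\qquad\text{on }\ell^2(X).
\end{equation}
Taking $P$ to be a single point shows that $\Delta\le1+\delta$.

Let $\theta(y)$ be the largest integer multiple of $\delta$ that is at most $\max(\Delta(y)-3\delta,0)$. Then $\theta\ge\Delta-4\delta$ everywhere. If $\theta(y)>0$, then $y\in W$ and $\theta(y)\le\Delta(y)-3\delta\le1-2\delta$.

\smallskip
\emph{Step 2: the projection.} Apply Proposition \ref{prop:sparse} to $F'$, with $\gamma=\min(\delta^3,\delta^2\beta(\delta))$. Split each tile $T$ according to the positive values of $\theta$. This gives at most $1/\delta$ parts. We keep the parts with at least $\delta^2|T|$ points and call them \emph{cells}. On each cell $N$, take the subspace of $\ell^2(N)$ given by Lemma \ref{lem:rip} for the constant $\theta|_N$ and the tolerance $\delta$. Let $p'\in\cA$ be the projection onto the direct sum of these subspaces.

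On a tile $T$, the discarded parts cost at most $\delta|T|$ in rank, and the rounding of dimensions costs at most $1/\delta\le\delta|T|$. The tiles miss a set of measure at most $\delta$. By \eqref{eq:mass} and \eqref{eq:trace},
\[
\tau_\mu(p')\ge\int\theta\,d\mu-3\delta\ge\tau_\mu(h)-10\delta.
\]

\smallskip
\emph{Step 3: the lower bound.} Let $\xi\ne0$ be a vector in the range of $p'$, supported on a finite union $Z$ of tiles in one orbit. By Proposition \ref{prop:sparse}(3), some tile $T\subset Z$ has at most $\gamma|T|$ points $v$ with $F'v\cap Z\ne\emptyset$. Keep the other points of $T$, remove $T$ from $Z$, and repeat. The points that are kept form an independent set. Let $P$ be its intersection with the union of the cells.

Each cell $N\subset T\subset Z$ satisfies $|N\setminus P|\le\gamma|T|\le\beta(\delta)|N|$. Put $\rho=1-\theta-\delta$. This function is constant on each cell and takes values in $[\delta,1]$. By Lemma \ref{lem:rip}, $\|1_{N\cap P}\xi\|^2\ge\rho|_N\,\|1_N\xi\|^2$. So the vector $\zeta=\rho^{-1}1_P\xi$ satisfies
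\[
r:=\langle\xi,\zeta\rangle=\sum_{v\in P}\frac{|\xi(v)|^2}{\rho(v)}\ge\|\xi\|^2,\qquad\|\zeta\|^2\le r/\delta.
\]
By \eqref{eq:diagonal} we have $1_P(1-h')1_P\le(\rho-\delta)1_P\le(1-\delta)\rho1_P$, and therefore $\langle(1-h')\zeta,\zeta\rangle\le(1-\delta)r$. Cauchy--Schwarz now gives
\[
r=\langle(1-h')\xi,\zeta\rangle+\langle h'\xi,\zeta\rangle\le\|\xi\|\sqrt{(1-\delta)r}+\langle h'\xi,\xi\rangle^{1/2}\sqrt{r/\delta}.
\]
Dividing by $\sqrt r$ and using $\sqrt r\ge\|\xi\|$, we obtain
\[
\langle h'\xi,\xi\rangle\ge\delta\big(1-\sqrt{1-\delta}\big)^2\|\xi\|^2\ge\tfrac14\delta^3\|\xi\|^2.
\]
Hence $p'h'p'\ge\frac14\delta^3p'$, and $p=up'u^*$ has the required properties.
\end{proof}

\subsection{Strict comparison and selflessness}\label{sub:final}

The product action of $G\times\Z/n\Z$ on $X\times\Z/n\Z$ is again free and minimal, and its crossed product is $M_n(A)$. Condition \eqref{star} passes to the larger group. So in proving strict comparison it is enough to consider $a,b\in A_+$.

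\begin{proposition}\label{prop:cantor}
If $X$ is the Cantor set and the action is free and minimal, then $A$ has strict comparison.
\end{proposition}

\begin{proof}
Let $a,b\in A_+$, with $b\ne0$ and $d_{\tau_\mu}(a)<d_{\tau_\mu}(b)$ for all $\mu\in\cM$. Suppose first that $\cM=\emptyset$. Lemma \ref{lem:dominate} gives a nonempty clopen $V$ with $1_V\precsim b$, and then $a\precsim1\precsim1_V\precsim b$ by Theorem \ref{thm:clopen}.

Now suppose that $\cM\ne\emptyset$. Fix $\ee>0$ and take $\delta,\kappa$ as in \eqref{eq:gap}. Applying Theorem \ref{thm:projection} to $f_\delta(b)$ gives a clopen set $V$ with $1_V\precsim b$ and $\mu(V)\ge\tau_\mu(f_\delta(b))-\kappa/2$. Applying it to $1-f_\ee(a)$ gives $c>0$, a projection $p$ and a clopen set $U$ with
\[
\|pf_\ee(a)p\|\le1-c,\qquad1-p\sim1_U,\qquad\mu(U)\le\tau_\mu(f_\ee(a))+\kappa/2.
\]
In particular $\mu(U)<\mu(V)$ for all $\mu\in\cM$.

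Put $a_1=(a-\ee)_+$. We have $f_\ee(a)a_1=a_1$ and $\|f_\ee(a)^{1/2}pf_\ee(a)^{1/2}\|\le1-c$. It follows that $a_1^{1/2}(1-p)a_1^{1/2}\ge ca_1$. By Theorem \ref{thm:clopen},
\[
a_1\precsim1-p\sim1_U\precsim1_V\precsim b.
\]
Since $\ee$ was arbitrary, $a\precsim b$.
\end{proof}

We now let $X$ be as in Theorem \ref{thm:comparison}, and fix an integer $d\ge\max(1,\dim X)$. Call a closed set $Z\subset X$ \emph{thin} if its translates by any $d+1$ distinct group elements have empty intersection. Translates of thin sets are thin.

\begin{lemma}\label{lem:thin}
Let $Z$ be a finite union of thin sets and let $c\in A_+$ be nonzero. There is $f\in C(X)$ with $0\le f\le1$, $f|_Z=1$ and $f\precsim c$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is a union of $m$ thin sets. Every orbit meets every nonempty open set infinitely often. So every nonempty open set contains $md$ disjoint translates of some nonempty open set $O$. By Lemma \ref{lem:dominate}, we can therefore find $\psi\in C(X)_+$ with nonempty open support $O$ and $\psi^{\oplus md}\precsim c$. It suffices to find, for a single thin set $Z$, a function $f_0\ge0$ with $f_0\ge1$ on $Z$ and $f_0\precsim\psi^{\oplus d}$. We then add the $m$ functions so obtained and truncate at $1$.

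By minimality, $Z$ is a union of closed sets $Z_1,\dots,Z_r$ with $g_iZ_i\subset O$ for some $g_i\in G$. After merging some of these sets, we may assume that the $g_i$ are distinct. No point lies in more than $d$ of the sets $g_iZ_i$. By compactness there are $k_i\in C_0(O)_+$, equal to $1$ on $g_iZ_i$, at most $d$ of which are nonzero at any point.

Choose $\xi_1,\dots,\xi_r\in\C^d$ such that any $d$ or fewer are linearly independent. Let $x\in M_{d,r}(C_0(O))$ have columns $k_i\xi_i$. Then $x^*x$ dominates a positive multiple of $\operatorname{diag}(k_1^2,\dots,k_r^2)$. Thus $f_0=\sum_ik_i\circ g_i$ satisfies $f_0\precsim\bigoplus_ik_i\precsim xx^*\precsim\psi^{\oplus d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
By Theorem \ref{thm:szabo}, $X$ has a countable $G$-invariant base of open sets with thin boundaries. Their indicators generate a separable $G$-invariant $C^*$-subalgebra of $\ell^\infty(X)$, which contains $C(X)$ and has totally disconnected spectrum. Let $\widetilde X$ be a minimal closed invariant subset of this spectrum. It maps onto $X$ by minimality. So the action on $\widetilde X$ is free, $\widetilde X$ is a Cantor set, and
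\[
A\subset\widetilde A:=C(\widetilde X)\rtimes_rG.
\]
Each locally constant function on $\widetilde X$ comes from a bounded function on $X$ which is continuous off a finite union of thin sets. Consequently, if $x=\sum_g\lambda_gf_g\in\widetilde A$ is a finite sum with locally constant coefficients, then there is a finite union $Z$ of thin sets such that $xk\in A$ for every $k\in C(X)$ vanishing on $Z$.

Let $a,b\in A_+$, with $b\ne0$ and $d_\tau(a)<d_\tau(b)$ for all tracial states $\tau$. Fix $\ee>0$ and put $a_1=(a-\ee)_+$. We first find orthogonal nonzero positive elements $b',c\in\overline{bAb}$ with $d_\tau(a_1)<d_\tau(b')$ for all $\tau$. Take $\delta,\kappa$ as in \eqref{eq:gap}. If the spectrum of $b$ meets $(0,\delta/2)$, let $b'=f_\delta(b)$ and obtain $c$ from $b$ by functional calculus. Otherwise the support projection $p$ of $b$ lies in $A$. The algebra $pAp$ is simple and infinite-dimensional, so it contains $m>\max(1,1/\kappa)$ pairwise orthogonal, pairwise equivalent positive elements of norm one. If $c_0$ is one of them, then $d_\tau(c_0)<\kappa$, and we may take $b'=(p-2c_0)_+$ and $c=(c_0-\frac12)_+$.

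Tracial states of $\widetilde A$ restrict to tracial states of $A$, so $a_1\precsim b'$ in $\widetilde A$ by Proposition \ref{prop:cantor}. Choose a finite sum $x$ as above with $\|x^*b'x-a_1\|<\ee$, and let $Z$ be the corresponding set. Let $f$ be given by Lemma \ref{lem:thin} for $Z$ and $c$, and put $k=(1-f)^{1/2}$. Then $xk\in A$, so in $A$ we have
\[
(a_1^{1/2}k^2a_1^{1/2}-\ee)_+\sim(ka_1k-\ee)_+\precsim b'.
\]
Since $a_1=a_1^{1/2}k^2a_1^{1/2}+a_1^{1/2}fa_1^{1/2}$, it follows that
\[
(a-3\ee)_+=(a_1-2\ee)_+\precsim b'\oplus f\precsim b'\oplus c\precsim b.
\]
Hence $a\precsim b$, and $A$ has strict comparison. If $\cM=\emptyset$, this means that $A$ is purely infinite. Otherwise Theorem \ref{thm:known}(4) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:selfless}]
The algebra $A$ is separable, simple and infinite-dimensional, and its tracial states correspond bijectively to $\cM$. So the three assertions follow from Theorem \ref{thm:comparison} and parts (2), (3) and (1) of Theorem \ref{thm:known}, respectively.
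\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:amalgam}]
The stable letter of an HNN extension has infinite order. So does $g_1g_2\in G_1*_HG_2$, for $g_i\in G_i\setminus H$. Thus $G$ satisfies \eqref{star}. If the crossed product is simple and has at most one tracial state, then the action is minimal and $|\cM|\le1$, so Theorem \ref{thm:selfless} applies. The converse is Theorem \ref{thm:known}(1).
\end{proof}

\begin{remark}
We do not know whether \eqref{star} can be dropped. The remaining groups have bounded exponent and finite subgroups of bounded order. Our argument also does not decide whether every $C^*$-simple group has a selfless reduced $C^*$-algebra (see \cite{KE}). Both the cycle cancelling and the tilings use functions on $X$, and we have no substitute for them inside $C_r^*(G)$.
\end{remark}

\begin{thebibliography}{GGKN}

\bibitem[AlS]{AlS} N. Alon and J. H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

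\bibitem[ACW]{ACW} T. Amrutam, E. Chen and M. Wasilewski, \emph{Spectral gap, rapid decay, and selflessness}, arXiv:2612.23190.

\bibitem[AGKP]{AGKP} T. Amrutam, D. Gao, S. Kunnawalkam Elayavalli and G. Patchell, \emph{Strict comparison in reduced group $C^*$-algebras}, Invent. Math. \textbf{242} (2025), 639--657.

\bibitem[ArS]{ArS} R. J. Archbold and J. S. Spielberg, \emph{Topologically free actions and ideals in discrete $C^*$-dynamical systems}, Proc. Edinburgh Math. Soc. \textbf{37} (1994), 119--124.

\bibitem[BDDW]{BDDW} R. Baraniuk, M. Davenport, R. DeVore and M. Wakin, \emph{A simple proof of the restricted isometry property for random matrices}, Constr. Approx. \textbf{28} (2008), 253--263.

\bibitem[Bel1]{Bel1} J. Bell, \emph{Selfless nonnuclear crossed products}, arXiv:2609.34011.

\bibitem[Bel2]{Bel2} J. Bell, \emph{Virtual $C^*$-selflessness}, arXiv:2612.03516.

\bibitem[BP]{BP} P. Boldrini and A. Prasad, \emph{Topologically free minimal actions without dynamical comparison}, arXiv:2607.01896.

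\bibitem[BKKO]{BKKO} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, \emph{$C^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem[ET]{ET} G. Elek and \'A. Tim\'ar, \emph{The almost finite--purely infinite dichotomy for minimal amenable ample groupoids}, arXiv:2610.06713.

\bibitem[GKPT]{GKPT} D. Gao, S. Kunnawalkam Elayavalli, G. Patchell and L. Teryoshin, \emph{Selfless reduced amalgamated free products and HNN extensions}, arXiv:2604.06982.

\bibitem[GGKN]{GGKN} E. Gardella, S. Geffen, J. Kranz and P. Naryshkin, \emph{Classifiability of crossed products by nonamenable groups}, J. Reine Angew. Math. \textbf{797} (2023), 285--312.

\bibitem[GK]{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. \textbf{639} (2010), 107--119.

\bibitem[GL]{GL} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

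\bibitem[Gou]{Gou} M. Gould, \emph{The selfless dichotomy}, arXiv:2606.09654.

\bibitem[Haa]{Haa} U. Haagerup, \emph{A new look at $C^*$-simplicity and the unique trace property of a group}, in: Operator algebras and applications, Abel Symp. 12, Springer, 2016.

\bibitem[Ken]{Ken} M. Kennedy, \emph{An intrinsic characterization of $C^*$-simplicity}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 1105--1119.

\bibitem[KS]{KS} D. Kerr and G. Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. \textbf{374} (2020), 1--31.

\bibitem[KE]{KE} S. Kunnawalkam Elayavalli, \emph{On a selfless path}, arXiv:2611.39904.

\bibitem[LS]{LS} M. Laca and J. Spielberg, \emph{Purely infinite $C^*$-algebras from boundary actions of discrete groups}, J. Reine Angew. Math. \textbf{480} (1996), 125--139.

\bibitem[Lin]{Lin} H. Lin, \emph{Strict comparison and stable rank one}, J. Funct. Anal. \textbf{289} (2025).

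\bibitem[McD]{McD} C. McDiarmid, \emph{On the method of bounded differences}, in: Surveys in combinatorics, 1989, London Math. Soc. Lecture Note Ser. 141, 148--188.

\bibitem[OW]{OW} D. S. Ornstein and B. Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. \textbf{48} (1987), 1--141.

\bibitem[Osa]{Osa} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem[Oza]{Oza} N. Ozawa, \emph{Proximality and selflessness for group $C^*$-algebras}, arXiv:2508.07938.

\bibitem[Rob1]{Rob} L. Robert, \emph{Selfless $C^*$-algebras}, Adv. Math. \textbf{478} (2025), Paper No. 110409.

\bibitem[Rob2]{Rob2} L. Robert, \emph{Strict comparison and selflessness}, arXiv:2609.15776.

\bibitem[RS]{RS} M. R{\o}rdam and A. Sierakowski, \emph{Purely infinite $C^*$-algebras arising from crossed products}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 273--293.

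\bibitem[Sza]{Sza} G. Szab\'o, \emph{The Rokhlin dimension of topological $\Z^m$-actions}, Proc. Lond. Math. Soc. \textbf{110} (2015), 673--694.

\bibitem[Thi]{Thi} H. Thiel, \emph{Ranks of operators and pureness of $C^*$-algebras}, arXiv:2610.06761.

\bibitem[Vig]{Vig} I. Vigdorovich, \emph{Selfless reduced $C^*$-algebras of linear groups}, arXiv:2602.10616.

\end{thebibliography}

\end{document}
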